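\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\pmo}{\{-1,1\}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\br}{\boldsymbol{r}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\Dyes}{\mathcal{D}_{\text{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\text{no}}}

\title{Adaptivity gives exponential savings for tolerant junta testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

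\begin{document}
\maketitle

\begin{abstract}
We show that for every constant $\delta>0$ and every $\eps\ge 1/\poly(k)$, an adaptive algorithm can tell with $\poly(k)$ queries whether a Boolean function is $O(\eps/k^{1/4+\delta})$-close to a $k$-junta or $\eps$-far from every $k$-junta. Earlier polynomial-query testers needed the smaller distance to be $\widetilde{O}(\eps/k)$. We also determine the non-adaptive query complexity of the problem with distances $\eps_1$ and $\eps_2$: for $\eps_1\le\eps_2/3000$ and $1/\poly(k)\le\eps_2\le 1/10$ it is $2^{\widetilde{\Theta}(\sqrt{k}\,\eps_1/\eps_2)}$ up to polynomial factors, where the upper bound is new and the lower bound is essentially that of \cite{PRW22}. Together these results give a junta testing problem, under the uniform distribution, that takes $\poly(k)$ adaptive queries and $2^{\Omega(k^{1/4-\delta})}$ non-adaptive ones.
\end{abstract}

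\section{Introduction}

This paper asks how much a tester of Boolean functions can gain by choosing its queries one at a time. An \emph{adaptive} tester may look at earlier answers before it picks the next query, whereas a \emph{non-adaptive} tester fixes all of its queries in advance. Juntas have long been the main example on which the two models are compared. A function $f\colon\zo^n\to\pmo$ is a \emph{$k$-junta} if it depends on at most $k$ of its variables, and the distance between two functions is the fraction of inputs on which they differ. An \emph{$(\eps_1,\eps_2)$-tester for $k$-juntas} is a randomized algorithm with query access to $f$ that accepts with probability at least $2/3$ if the distance from $f$ to the nearest $k$-junta is at most $\eps_1$, and rejects with probability at least $2/3$ if that distance is at least $\eps_2$.

The case $\eps_1=0$, first studied by Fischer et al.~\cite{FKRSS04}, is well understood. For constant $\eps_2$ the adaptive query complexity is $\Theta(k\log k)$ \cite{Bla09,Sag18}. The non-adaptive query complexity is $\widetilde{\Theta}(k^{3/2})$, by an algorithm of Blais \cite{Bla08} and a lower bound of Chen, Servedio, Tan, Waingarten and Xie \cite{CSTWX17}. So adaptivity helps here, by a polynomial factor.

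Much less is known about \emph{tolerant} testing \cite{PRR06}, in which $\eps_1>0$. When $\eps_1<\eps_2$ are constants, a line of work \cite{LW19,PRW22,CDLNS24,NP24} has shown that the non-adaptive query complexity is $2^{\widetilde{\Theta}(\sqrt{k})}$. Chen, Patel and Servedio \cite{CPS25}, improving on \cite{DMN19,ITW21}, gave an adaptive tester with $2^{\widetilde{O}(k^{1/3})}$ queries. This separates the two models by a quasi-polynomial amount, in a regime where both upper bounds are exponential in a power of $k$. The known adaptive lower bounds \cite{CP23,TY26} are superpolynomial only when the gap $\eps_2-\eps_1$ tends to zero.

One may instead insist on $\poly(k/\eps_2)$ queries and ask how large $\eps_1$ can be. Diakonikolas et al.~\cite{DLM+07} observed that the tester of \cite{FKRSS04} allows $\eps_1=\poly(\eps_2/k)$. Blais, Canonne, Eden, Levi and Ron \cite{BCELR19} gave a $(\rho\eps_2/16,\eps_2)$-tester with $O(k\log k/(\eps_2\rho(1-\rho)^k))$ queries, which in the polynomial regime yields $\eps_1=\widetilde{O}(\eps_2/k)$. As far as we know this has not been improved. The polynomial-query algorithms of \cite{BCELR19,DMN19,ITW21} that tolerate more noise solve an easier problem, in which they need only reject functions that are far from $k'$-juntas for some $k'\ge 2k$. On the negative side, Pallavoor, Raskhodnikova and Waingarten \cite{PRW22} showed that non-adaptive testers need exponentially many queries when $\eps_2/\eps_1=k^{1/2-\Omega(1)}$.

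\subsection{Our results}

Our main result is an adaptive tester whose tolerance lies well beyond this non-adaptive barrier. None of the query bounds below depend on $n$.

\begin{theorem}\label{thm:adaptive}
There is an absolute constant $c>0$ such that the following holds. Let $k,r\ge1$ be integers, let $\eps_2\in(0,1/2)$, and let
\[
\eps_1=\frac{c\,\eps_2}{k^{1/4}\big(k^{1/r}+\sqrt{\ln(k/\eps_2)}\big)}.
\]
Then there is an adaptive $(\eps_1,\eps_2)$-tester for $k$-juntas that makes $(2k+1)^r\cdot\poly(k/\eps_2)$ queries.
\end{theorem}

Our second result shows that the barrier of \cite{PRW22} can be reached without adaptivity, and gives a tradeoff for all larger values of $\eps_1$ up to a constant fraction of $\eps_2$.

\begin{theorem}\label{thm:nonadaptive}
Let $k\ge1$, $\eps_2\in(0,1/2)$ and $\eps_1\le\eps_2/3000$. There is a non-adaptive $(\eps_1,\eps_2)$-tester for $k$-juntas that makes
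\[
\poly(k/\eps_2)\cdot\exp\Big(O\Big(\sqrt{k}\cdot\frac{\eps_1}{\eps_2}\cdot\log^2(k/\eps_2)\Big)\Big)
\]
queries. If $\eps_1\le\eps_2/(3000\sqrt{k})$, it makes only $\poly(k/\eps_2)$ queries.
\end{theorem}

The next theorem says that the exponent in Theorem~\ref{thm:nonadaptive} is optimal up to the logarithmic factors. Its proof uses the construction of \cite{PRW22} with minor changes. We include it because we need the whole range of parameters.

\begin{theorem}\label{thm:lower}
Let $n\ge2k$, $2^{-k/2}\le\eps_2\le1/10$ and $\eps_1<\eps_2$. Every non-adaptive $(\eps_1,\eps_2)$-tester for $k$-juntas makes at least $2^{\sqrt{k}\,\eps_1/(48\eps_2)-2}$ queries.
\end{theorem}

Taking $r=\lceil2/\delta\rceil$ in Theorem~\ref{thm:adaptive} gives the separation in the title.

\begin{corollary}\label{cor:gap}
Fix $\delta\in(0,1/4)$, and let $k$ be sufficiently large and $n\ge2k$. Then $(k^{-1/4-\delta},1/10)$-testing of $k$-juntas can be done with $k^{O(1/\delta)}$ adaptive queries, while its non-adaptive query complexity is $2^{\widetilde{\Theta}(k^{1/4-\delta})}$.
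\end{corollary}

An exponential gap for juntas was known in the distribution-free model \cite{LCSSX18}. To our knowledge Corollary~\ref{cor:gap} is the first one under the uniform distribution.

We do not settle the adaptive problem. In particular, whether $\poly(k)$ queries suffice for constant $\eps_1$ and $\eps_2$ remains open, and we have no evidence that the exponent $1/4$ is optimal. Also, our bounds concern queries only. Both testers enumerate $(k/\eps_2)^{O(k)}$ sets.

\subsection{High-level overview of our approach}

As in \cite{FKRSS04,BCELR19}, we first split the variables at random into $m=\poly(k/\eps_2)$ parts. Call a set of $m-k$ parts a \emph{candidate}. The task is to decide whether some candidate $Y$ has small influence $I(Y)$. It is easy to estimate the influence of any one candidate, but there are exponentially many of them. So we look for lower bounds on $I(Y)$ that can be computed for \emph{all} $Y$ from one small set of queries.

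The adaptive tester keeps a list $\calY$ of candidates that have not yet been ruled out, in the manner of the halving algorithm \cite{Lit88}. In each round it tailors its queries to the uniform distribution on $\calY$. This is the only use of adaptivity. It is enough for a round to rule out a $1/\poly(k/\eps_2)$ fraction of $\calY$, so our lower bounds have to be valid for every candidate but large only on average over $\calY$.

Parts that lie in at least half of the surviving candidates are easy to handle, and at most $2k$ parts do not. Suppose then that the candidates are subsets of a set of size $2k$, and that each has constant influence. Reveal the coordinates of a candidate $Y$ one at a time, and follow the conditional expectation of the function. Let $V(Y)$ be the expected total distance that this martingale travels. For a parity $V(Y)=1$, and for a majority $V(Y)$ is about $\sqrt{|Y|}$. We give one lower bound for each kind of behavior.

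\begin{enumerate}
\item If $V(Y)$ is small, then the function has a large boundary. We show that any set of points that meets every bichromatic edge in the directions of $Y$ has measure $\Omega(1/V(Y))$. This is a form of Margulis's inequality \cite{Mar74} in which $V(Y)$ replaces the total influence. The measure of the smallest such set is a lower bound on $I(Y)$, and it can be approximated for all $Y$ at once by querying small Hamming balls.

\item If $V(Y)$ is large, then we can learn about $Y$ from the martingales of \emph{other} candidates. The signs of the martingale increments of a set $Z$, restricted to the coordinates in $Y\cap Z$, form a sub-Gaussian test function that is orthogonal to every function not depending on $Y$. Averaging over a random $\bZ\sim\calY$ gives a lower bound on $I(Y)$ that is typically $\widetilde{\Omega}(V/\sqrt{k})$, where $V$ is the average value of $V(\bZ)$. The algorithm only has to estimate one number for each coordinate.
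\end{enumerate}

The two bounds meet at $V=k^{1/4}$, which gives Theorem~\ref{thm:adaptive}. The combination of these two bounds is the main new idea of the paper.

The non-adaptive tester uses only a boundary statistic. It follows the plan that \cite{PRW22} used for monotonicity, which is to apply a robust form of Talagrand's inequality \cite{Tal93,KMS18}. To obtain the tradeoff we apply the inequality to blocks of $d^2$ coordinates. We then average over a block using Hamming balls of radius only $\widetilde{O}(d)$, by means of Chebyshev polynomials, as in the local estimators of Nadimpalli and Patel \cite{NP24}. We prove both isoperimetric inequalities by one stopping time argument; see \cite{EG22} for earlier martingale proofs of inequalities of this type.

\subsection{Organization and Notation}

Section~\ref{sec:reduction} reduces junta testing to a question about candidates, and Section~\ref{sec:martingale} proves the martingale inequalities. We prove Theorems~\ref{thm:adaptive}, \ref{thm:nonadaptive} and \ref{thm:lower} in Sections~\ref{sec:adaptive}, \ref{sec:nonadaptive} and \ref{sec:lower}, respectively.

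Random variables are written in boldface. Points are drawn uniformly, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the corresponding $L^2$ space. We write $x^{(i)}$ for $x$ with coordinate $i$ flipped. A pair of points is \emph{bichromatic} if the function under discussion takes different values on them. For $H\subseteq[n]$, the \emph{influence} of $H$ on $f$ is
\[
\Inf(H)=\sum_{S\,:\,S\cap H\ne\emptyset}\widehat{f}(S)^2 .
\]

\section{Reducing from junta testing to finding a candidate of small influence}\label{sec:reduction}

Let $m=\lceil100k^2(k+1)^2/\eps_2^2\rceil$. A \emph{candidate} is a set $Y\subseteq[m]$ of size $m-k$. Both testers begin by drawing a uniformly random map $\pi\colon[n]\to[m]$, which then stays fixed. Statements like the following are standard \cite{FKRSS04,Bla09,BCELR19}, and we give a proof in Appendix~\ref{app:partition}.

\begin{lemma}\label{lem:partition}
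If $f$ is $\eps_1$-close to a $k$-junta, then some candidate $Y$ has $\Inf(\pi^{-1}(Y))\le4\eps_1$. If $f$ is $\eps_2$-far from every $k$-junta, then with probability at least $0.99$ every candidate $Y$ has $\Inf(\pi^{-1}(Y))\ge\eps_2$.
\end{lemma}

Next we replace each part by a single bit. Let $\Omega=\zo^n\times\zo^n$. Given a map $\phi\colon[n]\to[t]$, define $g=g_\phi\colon\Omega\times\zo^t\to\pmo$ by
\[
g\big((z^0,z^1),u\big)=f(y),\qquad\text{where } y_\ell=z^{u_{\phi(\ell)}}_\ell\ \text{ for each }\ell\in[n].
\]
One query to $g$ costs one query to $f$. From now on a \emph{point} is an element $x=(\omega,u)$ of $\Omega\times\zo^t$, its \emph{coordinates} are the $t$ bits of $u$, and the ball of radius $D$ around it consists of the points obtained by flipping at most $D$ coordinates. Such a ball has at most $(t+1)^D$ points.

For $Y\subseteq[t]$, a \emph{$Y$-subcube} is obtained by fixing $\omega$ and the coordinates outside $Y$. Let $\Av_Y$ be the operator that averages a function over each $Y$-subcube. These operators are orthogonal projections, and $\Av_Y\Av_Z=\Av_{Y\cup Z}$. Since $g$ is $\pm1$-valued, we may define
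\begin{equation}\label{eq:I}
I(Y)=\|g-\Av_Yg\|^2=\E\big[|g-\Av_Yg|\big]=\E\big[1-(\Av_Yg)^2\big].
\end{equation}
The set function $I$ is monotone and subadditive.

Rerandomizing the coordinates in $Y$ has the effect of rerandomizing each part $\phi^{-1}(i)$, $i\in Y$, independently with probability $1/2$. Hence
\begin{equation}\label{eq:fourier}
I(Y)=\sum_{S\subseteq[n]}\widehat{f}(S)^2\big(1-2^{-|\phi(S)\cap Y|}\big),
\qquad\text{so}\qquad
\frac{\Inf(\phi^{-1}(Y))}{2}\le I(Y)\le\Inf(\phi^{-1}(Y)).
\end{equation}

Finally, let $C^*_Y$ be the set of points at which $g$ takes the minority value of their $Y$-subcube, with ties broken arbitrarily in each subcube. This set meets every bichromatic pair that lies in a common $Y$-subcube. In a subcube with mean $\mu$ it has density $(1-|\mu|)/2\le(1-\mu^2)/2$, so
\begin{equation}\label{eq:minority}
\Pr[\bx\in C^*_Y]\le I(Y)/2 .
\end{equation}

\section{Three martingale inequalities}\label{sec:martingale}

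Let $Y\subseteq[t]$ be partitioned into blocks $B_1,\dots,B_M$. Write $B_{>j}$ and $B_{\ge j}$ for the corresponding unions of blocks, and define
\[
\Delta_j=\Av_{B_{>j}}g-\Av_{B_{\ge j}}g .
\]
These are the increments of the conditional expectation of $g$ when the blocks are revealed in order. The function $\Delta_j$ is the orthogonal projection of $g$ onto the space of functions that do not depend on $B_{>j}$ and that average to zero over $B_j$. These spaces are mutually orthogonal, and so $\sum_j\|\Delta_j\|^2=I(Y)$. We write $\bx^j$ for the point obtained from $\bx$ by rerandomizing $B_j$.

\begin{lemma}\label{lem:stopping}
Let $a_1\ge a_2\ge\dots\ge a_M$ be $\zo$-valued functions such that $a_j$ does not depend on $B_{\ge j}$. Then
\[
I(Y)\le\sum_{j=1}^M\E\Big[a_j(\bx)\cdot\big|\Delta_j(\bx)-\Delta_j(\bx^j)\big|\cdot\ind\{g(\bx)\ne g(\bx^j)\}\Big]+\Pr[a_M(\bx)=0].
\]
\end{lemma}

\begin{proof}
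We split $I(Y)=\sum_j\E[a_j\Delta_j^2]+\sum_j\E[(1-a_j)\Delta_j^2]$. The function $a_j\Delta_j$ does not depend on $B_{>j}$ and averages to zero over $B_j$. Therefore
\[
\E[a_j\Delta_j^2]=\langle a_j\Delta_j,g\rangle=\frac12\E\Big[a_j(\bx)\big(\Delta_j(\bx)-\Delta_j(\bx^j)\big)\big(g(\bx)-g(\bx^j)\big)\Big],
\]
and this is at most the $j$th term in the statement.

For the second sum, put $a_0=1$. The indicator $a_{l-1}-a_l$ does not depend on $B_{\ge l}$. On any $B_{\ge l}$-subcube, the average of $\sum_{j\ge l}\Delta_j^2$ is the variance of $g$ there, which is at most $1$. Thus
\[
\sum_j\E[(1-a_j)\Delta_j^2]=\sum_l\E\Big[(a_{l-1}-a_l)\sum_{j\ge l}\Delta_j^2\Big]\le\sum_l\E[a_{l-1}-a_l]=\Pr[a_M(\bx)=0].\qedhere
\]
\end{proof}

\subsection{A short martingale forces a large boundary}

When the blocks are the single coordinates of $Y$ in increasing order, we write $\Delta_{Y,i}$ for the increment at $i\in Y$. Explicitly,
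\begin{equation}\label{eq:delta}
\Delta_{Y,i}(x)=\E\big[\big(g(\bx')-g(\bx'^{(i)})\big)/2\big],
\end{equation}
where $\bx'$ is $x$ with the coordinates $\{j\in Y:j>i\}$ rerandomized. In particular $|\Delta_{Y,i}|\le1$, and $\Delta_{Y,i}$ changes sign when coordinate $i$ is flipped. Let
\[
V(Y)=\sum_{i\in Y}\E\big[|\Delta_{Y,i}|\big].
\]
A \emph{$Y$-cover} is a set of points that meets every bichromatic pair $\{x,x^{(i)}\}$ with $i\in Y$.

\begin{lemma}\label{lem:margulis}
For every $Y$-cover $C$ and every $L\ge1$, we have $I(Y)\le4L\cdot\Pr[\bx\in C]+V(Y)/L$.
\end{lemma}

\begin{proof}
Let $a_i$ be the indicator of $\sum_{j\in Y,\,j<i}|\Delta_{Y,j}|\le L$, and let $w_i=a_i|\Delta_{Y,i}|$. Then $w_i(x)=w_i(x^{(i)})$, and $\sum_iw_i\le L+1$ at every point. By Markov's inequality, the probability that some $a_i$ is zero is at most $V(Y)/L$. Rerandomizing coordinate $i$ flips it with probability $1/2$, and a flip changes $\Delta_{Y,i}$ by $2|\Delta_{Y,i}|$. So Lemma~\ref{lem:stopping} gives
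\[
I(Y)-\frac{V(Y)}{L}\le\sum_{i\in Y}\E\big[w_i(\bx)\,\ind\{g(\bx)\ne g(\bx^{(i)})\}\big]
\le\sum_{i\in Y}\E\big[w_i(\bx)\big(\ind_C(\bx)+\ind_C(\bx^{(i)})\big)\big].
\]
The right-hand side equals $2\E[\ind_C\sum_iw_i]\le2(L+1)\Pr[\bx\in C]$.
\end{proof}

\subsection{Bounding the influence of one set by the martingale of another}

Let $\psi(\eta)=\eta\sqrt{2\ln(4/\eta)}$, with $\psi(0)=0$. This function is increasing on $[0,1]$. Part (b) below is proved in the same way as the level-one inequality \cite{Tal96}.

\begin{lemma}\label{lem:transfer}
For all $Y,Z\subseteq[t]$ and all nonnegative numbers $c_i$:
\begin{enumerate}
\item[(a)] $\sum_{i\in Y\cap Z}\E[\Delta_{Z,i}^2]\le I(Y)$;
\item[(b)] $\sum_{i\in Y\cap Z}c_i\,\E[|\Delta_{Z,i}|]\le\psi(I(Y))\cdot\big(\sum_{i\in Y\cap Z}c_i^2\big)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=g-\Av_Yg$. Suppose that $i\in Y\cap Z$, and that $v_i$ is a function that changes sign when coordinate $i$ is flipped and does not depend on the later coordinates of $Z$. Since $\Av_Yg$ does not depend on coordinate $i$, we have
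\begin{equation}\label{eq:test}
\langle h,v_i\rangle=\langle g,v_i\rangle=\langle\Delta_{Z,i},v_i\rangle .
\end{equation}

For (a), take $v_i=\Delta_{Z,i}$ and $v=\sum_{i\in Y\cap Z}v_i$. The left-hand side of (a) is $\|v\|^2$, and by (\ref{eq:test}) it is also $\langle h,v\rangle$. Hence $\|v\|^2\le\|h\|^2=I(Y)$.

For (b), take $v_i=c_i\,\mathrm{sgn}(\Delta_{Z,i})$, where $\mathrm{sgn}(0)=0$, and again let $v=\sum_{i\in Y\cap Z}v_i$. By (\ref{eq:test}) the left-hand side of (b) is $\langle h,v\rangle$. Let $\sigma^2=\sum_{i\in Y\cap Z}c_i^2$ and $\eta=I(Y)$; we may assume that both are positive. The $v_i$ are martingale increments with $|v_i|\le c_i$, so $\E[e^{\lambda|v|}]\le2e^{\lambda^2\sigma^2/2}$ for every $\lambda>0$. By (\ref{eq:I}), $|h|/\eta$ is a probability density, and it is at most $2/\eta$. Jensen's inequality gives
\[
\lambda\cdot\E\Big[\frac{|h|}{\eta}\,|v|\Big]\le\ln\E\Big[\frac{|h|}{\eta}\,e^{\lambda|v|}\Big]\le\ln\frac4\eta+\frac{\lambda^2\sigma^2}{2}.
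\]
The choice $\lambda=\sqrt{2\ln(4/\eta)}/\sigma$ yields $\langle h,v\rangle\le\psi(\eta)\sigma$.
\end{proof}

\subsection{A boundary statistic for blocks}

We return to an arbitrary partition of $Y$ into $M$ blocks, some of which may be empty. Define
\[
s(x)=\sum_{j=1}^M\Pr\big[g(\bx^j)\ne g(x)\mid\bx=x\big]
\qquad\text{and}\qquad
\Psi=\sum_{j=1}^M\E\left[\frac{\ind\{g(\bx)\ne g(\bx^j)\}}{1+s(\bx)+s(\bx^j)}\right].
\]

\begin{lemma}\label{lem:talagrand}
We have $I(Y)/(42\sqrt{M})\le\Psi\le I(Y)$.
\end{lemma}

\begin{proof}
The pair $(\bx,\bx^j)$ is exchangeable, and if it is bichromatic then it meets $C^*_Y$. So by (\ref{eq:minority}),
\[
\Psi\le2\E\Big[\ind_{C^*_Y}(\bx)\cdot\frac{s(\bx)}{1+s(\bx)}\Big]\le I(Y).
\]

For the lower bound, we charge each bichromatic pair to the endpoint with the larger value of $s$. Let
\[
\tau(x)=\sum_j\Pr\big[g(\bx^j)\ne g(x)\text{ and }s(\bx^j)\le s(x)\mid\bx=x\big],
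\qquad
w_j(x)=\E\big[(\Delta_j(x)-\Delta_j(\bx^j))^2\mid\bx=x\big].
\]
Then $w_j\le4$, the function $w_j$ does not depend on $B_{>j}$, and $\E[\sum_jw_j]=2I(Y)$. Let $a_j$ be the indicator of $\sum_{l<j}w_l\le4$. We have $\sum_ja_jw_j\le8$ at every point, and $\Pr[a_M(\bx)=0]\le I(Y)/2$ by Markov's inequality.

The expression inside the $j$th expectation in Lemma~\ref{lem:stopping} is symmetric in $\bx$ and $\bx^j$. We may therefore restrict it to the event $s(\bx^j)\le s(\bx)$, losing a factor of at most $2$. Applying Cauchy--Schwarz over $j$ and $\bx^j$, for each fixed value of $\bx$, we obtain
\begin{equation}\label{eq:tau}
\frac{I(Y)}{2}\le2\E\big[\sqrt{8\,\tau(\bx)}\big],\qquad\text{and so}\qquad I(Y)\le12\E\big[\sqrt{\tau(\bx)}\big].
\end{equation}

If $x,x'$ is a bichromatic pair in a common $B_j$-subcube, then the $j$th terms of $s(x)$ and $s(x')$ add up to $1$. Thus $\tau(x)>0$ implies $s(x)\ge1/2$, and hence $1+2s(x)\le4s(x)$. This gives $\Psi\ge\E[\tau/(4s)]$, where $0/0$ is read as $0$. Since $s\le M$, we also have $\Psi\ge\E[s]/(3M)$. By Cauchy--Schwarz,
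\[
\E\big[\sqrt{\tau}\big]^2\le\E\Big[\frac{\tau}{4s}\Big]\cdot\E[4s]\le12M\,\Psi^2 .
\]
The lemma follows from (\ref{eq:tau}), as $12\sqrt{12}<42$.
\end{proof}

\section{The adaptive tester}\label{sec:adaptive}

In this section we prove Theorem~\ref{thm:adaptive}. We work with $g=g_\pi$, so $t=m$. Set
\[
\alpha=4\eps_1,\qquad\beta=\eps_2/2,\qquad L=k^{1/4},\qquad\rho=(2k)^{1/r}.
\]
By Lemma~\ref{lem:partition} and (\ref{eq:fourier}), it suffices to distinguish the \emph{yes-case}, in which some candidate has $I(Y)\le\alpha$, from the \emph{no-case}, in which every candidate has $I(Y)\ge\beta$.

\subsection{A cover that can be computed locally}

To use Lemma~\ref{lem:margulis} we need a small cover whose measure can be estimated for all $Y$ together. We use a standard distributed algorithm for vertex cover (see \cite{KMW06,PR07}).

\begin{lemma}\label{lem:cover}
For every set $Y$ of at most $2k$ coordinates there is a $Y$-cover $C_Y$ with $\Pr[\bx\in C_Y]\le\rho\cdot I(Y)$. Whether $x\in C_Y$ can be computed from the values of $g$ at the points obtained from $x$ by flipping at most $r$ coordinates of $Y$.
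\end{lemma}

\begin{proof}
Call a bichromatic pair $\{x,x^{(i)}\}$ with $i\in Y$ an edge, and give each edge weight $1/(2k)$. The \emph{load} of a point is the total weight of its edges, and a point is \emph{heavy} if its load is at least $1/\rho$. Repeat the following step $r-1$ times: simultaneously multiply by $\rho$ the weight of every edge that has no heavy endpoint. Let $C_Y$ be the final set of heavy points. After $j$ steps the load of $x$ depends only on points at distance at most $j+1$ from $x$, which proves the last assertion.

An edge that was multiplied in every step has final weight $\rho^{r-1}/(2k)=1/\rho$, so its endpoints are heavy. Every other edge had a heavy endpoint at some step, and heavy points stay heavy. So $C_Y$ is a $Y$-cover.

Loads are initially at most $1$. They remain so, since the load of a heavy point does not change and any other load grows by a factor of at most $\rho$. Every edge meets $C^*_Y$, so by (\ref{eq:minority}),
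\[
\Pr[\bx\in C_Y]\le\rho\cdot\E[\mathrm{load}(\bx)]\le2\rho\cdot\E\big[\mathrm{load}(\bx)\,\ind_{C^*_Y}(\bx)\big]\le\rho\cdot I(Y).\qedhere
\]
\end{proof}

\subsection{One round}

Fix a nonempty family $\calY$ of candidates, and let $\bY$ and $\bZ$ be uniform over $\calY$. Let $q_i=\Pr[i\in\bZ]$, and define the sets of \emph{frequent} and \emph{rare} coordinates by
\[
F=\{i:q_i\ge1/2\}\qquad\text{and}\qquad R=\{i:0<q_i<1/2\}.
\]
Each candidate omits exactly $k$ coordinates, so $\sum_i(1-q_i)=k$ and hence $|R|\le2k$. For $Y\in\calY$ we define three statistics:
\begin{align*}
\Phi_1(Y)&=\E_{\bZ}\Big[\sum_{i\in Y\cap\bZ\cap F}\E\big[\Delta_{\bZ\cap F,i}^2\big]\Big],\\
\Phi_2(Y)&=\Pr[\bx\in C_{Y\cap R}],\\
\Phi_3(Y)&=\E_{\bZ}\Big[\sum_{i\in Y\cap\bZ\cap R}\frac{1}{q_i}\,\E\big[|\Delta_{\bZ\cap R,i}|\big]\Big].
\end{align*}
The inner expectations are over a uniform point. We combine the statistics into a \emph{score} $\Phi$, which we compare with a \emph{threshold} $T$:
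\[
\Phi(Y)=2\Phi_1(Y)+4L\,\Phi_2(Y)+\frac{\Phi_3(Y)}{L},
\qquad
T(Y)=2\alpha+4L\rho\alpha+\frac{\psi(\alpha)}{L}\Big(\sum_{i\in Y\cap R}\frac1{q_i}\Big)^{1/2}.
\]
The threshold can be computed without any queries. The next three claims show that a candidate of small influence never exceeds its threshold, that in the no-case many candidates do, and that all scores can be estimated together.

\begin{claim}\label{cl:sound}
If $Y\in\calY$ and $I(Y)\le\alpha$, then $\Phi(Y)\le T(Y)$.
\end{claim}

\begin{proof}
Lemma~\ref{lem:transfer}(a) gives $\Phi_1(Y)\le\alpha$. Lemma~\ref{lem:cover} and the monotonicity of $I$ give $\Phi_2(Y)\le\rho\alpha$. By Lemma~\ref{lem:transfer}(b) with $c_i=1/q_i$, followed by Jensen's inequality,
\[
\Phi_3(Y)\le\psi(\alpha)\cdot\E_{\bZ}\Big[\Big(\sum_{i\in Y\cap\bZ\cap R}\frac1{q_i^2}\Big)^{1/2}\Big]\le\psi(\alpha)\Big(\sum_{i\in Y\cap R}\frac1{q_i}\Big)^{1/2}.\qedhere
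\]
\end{proof}

\begin{claim}\label{cl:complete}
In the no-case, $\Pr[\Phi(\bY)\ge T(\bY)+\beta/2]\ge\beta/(32k)$.
\end{claim}

\begin{proof}
Averaging over $\bY$ multiplies the $i$th term of $\Phi_1$ and of $\Phi_3$ by $q_i$. Since $\bY$ and $\bZ$ have the same distribution,
\[
\E[\Phi_1(\bY)]\ge\tfrac12\E[I(\bY\cap F)]\qquad\text{and}\qquad\E[\Phi_3(\bY)]=\E[V(\bY\cap R)].
\]
Lemma~\ref{lem:margulis} shows that $I(Y\cap R)\le4L\,\Phi_2(Y)+V(Y\cap R)/L$ for each $Y$. By subadditivity,
\[
\E[\Phi(\bY)]\ge\E\big[I(\bY\cap F)+I(\bY\cap R)\big]\ge\E[I(\bY)]\ge\beta .
\]

On the other hand, $\E[\sum_{i\in\bY\cap R}1/q_i]=|R|\le2k$. Using Jensen's inequality and $L=k^{1/4}$, we get
\[
\E[T(\bY)]\le\alpha\Big(2+4k^{1/4}\rho+2k^{1/4}\sqrt{\ln(4/\alpha)}\Big).
\]
We have $\rho\le2k^{1/r}$ and $\ln(4/\alpha)\le\ln(1/c)+O(\ln(k/\eps_2))$. So the right-hand side is $O(c\sqrt{\ln(1/c)})\cdot\eps_2$, which is at most $\beta/4$ when $c$ is a small enough absolute constant.

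Thus $\E[\Phi(\bY)-T(\bY)]\ge3\beta/4$. Since $\Phi_1,\Phi_2\le1$ and $\Phi_3\le|R|$, we always have $\Phi-T\le8k$. The claim follows.
\end{proof}

\begin{claim}\label{cl:estimate}
For any $\xi\in(0,1/2)$, one can use $(2k+1)^r\cdot\poly(k/\eps_2)\cdot\log(1/\xi)$ queries to compute estimates $\widehat{\Phi}(Y)$ such that, with probability at least $1-\xi$, we have $|\widehat{\Phi}(Y)-\Phi(Y)|\le\beta/8$ for all $Y\in\calY$.
\end{claim}

\begin{proof}
The statistics $\Phi_1$ and $\Phi_3$ are sums over the coordinates of $Y$ of terms that do not depend on $Y$:
\[
\Phi_1(Y)=\sum_{i\in Y\cap F}q_i\,\E\big[\Delta_{\bZ\cap F,i}(\bx)^2\mid i\in\bZ\big],
\qquad
\Phi_3(Y)=\sum_{i\in Y\cap R}\E\big[|\Delta_{\bZ\cap R,i}(\bx)|\mid i\in\bZ\big].
\]
The algorithm knows $\calY$, so it can sample $\bZ$ conditioned on $i\in\bZ$. Given $\bZ$ and $\bx$, averaging $\ell$ samples in (\ref{eq:delta}) estimates the increment by a number in $[-1,1]$, with expected absolute error at most $1/\sqrt{\ell}$. Squaring this number, or taking its absolute value, gives a bounded estimator of the conditional expectation with bias at most $2/\sqrt{\ell}$. By Hoeffding's inequality, $\poly(m/\beta)\log(1/\xi)$ queries estimate all of the at most $m$ terms to within $\beta/(48m)$, except with probability $\xi/2$. These errors contribute at most $\beta/16$ to any score.

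For $\Phi_2$, draw $O((L/\beta)^2(k\log m+\log(1/\xi)))$ independent points. For each of them, query the at most $(2k+1)^r$ points obtained by flipping at most $r$ coordinates of $R$. By Lemma~\ref{lem:cover} this determines, for every $Y$, which of the sampled points lie in $C_{Y\cap R}$. There are at most $m^k$ candidates. So by Hoeffding's inequality and a union bound, all the empirical values of $\Phi_2$ are accurate to within $\beta/(64L)$, except with probability $\xi/2$. This contributes at most another $\beta/16$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:adaptive}}

Let $N=\lceil32k^2(\ln m)/\beta\rceil+1$. After drawing $\pi$, the tester proceeds as follows.
\begin{enumerate}
\item Let $\calY$ be the family of all candidates.
\item Repeat $N$ times. Estimate the scores for the current family $\calY$ using Claim~\ref{cl:estimate} with $\xi=1/(100N)$. Remove from $\calY$ every $Y$ with $\widehat{\Phi}(Y)>T(Y)+\beta/4$. If $\calY$ is now empty, reject.
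\item Accept.
\end{enumerate}
The tester makes $(2k+1)^r\cdot\poly(k/\eps_2)$ queries. With probability at least $0.98$, the conclusion of Lemma~\ref{lem:partition} holds and the estimates in every round are accurate. Assume that this happens.

In the yes-case, Claim~\ref{cl:sound} shows that a candidate with $I(Y)\le\alpha$ is never removed, so the tester accepts. In the no-case, Claim~\ref{cl:complete} shows that each round removes at least a $\beta/(32k)$ fraction of $\calY$. Since $m^k(1-\beta/(32k))^N<1$, the tester rejects. \qed

\section{The non-adaptive tester}\label{sec:nonadaptive}

In this section we prove Theorem~\ref{thm:nonadaptive}. The tester estimates the statistic $\Psi$ of Lemma~\ref{lem:talagrand}. We first show that small balls are enough for this, even when the blocks are large.

\subsection{Estimating the boundary statistic from small balls}

\begin{lemma}\label{lem:local}
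Let $d\ge1$ be an integer and let $\gamma\in(0,1)$. Put $D=1$ if $d=1$, and $D=d\lceil\log_3(1/\gamma)\rceil$ otherwise. Let $Y\subseteq[t]$ be partitioned into $M$ blocks of size at most $d^2$. Then there is a real-valued function $W$ such that:
\begin{enumerate}
\item[(a)] $W(x)$ can be computed from the values of $g$ on the ball of radius $2D$ around $x$;
\item[(b)] $|W(x)|\le2M(t+1)^{D/2}$ for all $x$;
\item[(c)] $|\E[W(\bx)]-\Psi|\le4M^2\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with a polynomial $p$ of degree $D$ such that $p(0)=1$ and $|p(z)|\le\gamma$ for $z\in\{1,\dots,d^2\}$. For $d=1$ take $p(z)=1-z$. For $d\ge2$ take
\[
p(z)=\left(\frac{\mathrm{T}_d\big(1+2(1-z)/d^2\big)}{\mathrm{T}_d(1+2/d^2)}\right)^{\lceil\log_3(1/\gamma)\rceil},
\]
where $\mathrm{T}_d$ is the Chebyshev polynomial of degree $d$. The numerator lies in $[-1,1]$ for $z\in[1,d^2]$. The denominator is at least $3$, because $\mathrm{T}_d(1+y)\ge1+d^2y$ for $y\ge0$.

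The operator $\mathcal{L}_j=\sum_{i\in B_j}(\mathrm{Id}-\Av_{\{i\}})$ is self-adjoint with eigenvalues in $\{0,1,\dots,d^2\}$, and $\Av_{B_j}$ is the projection onto its kernel. So $P_j=p(\mathcal{L}_j)$ satisfies $\|P_j-\Av_{B_j}\|\le\gamma$ and $\|P_j\|\le1$ in operator norm. Moreover, $P_j$ acts on $\zo^t$ as convolution with a vector of coefficients supported on the ball of radius $D$. Applying $P_j$ to a point mass shows that this vector has Euclidean norm at most $1$. Its $\ell_1$ norm is therefore at most $(t+1)^{D/2}$.

For $\theta\in(0,1)$ let $h^{\pm}_\theta=\ind\{g=\pm1\}\cdot\theta^{s}$. Since $\int_0^1\theta^{a}\,d\theta=1/(1+a)$, we can write
\[
s=\frac12\sum_j\big(1-g\cdot\Av_{B_j}g\big)
\qquad\text{and}\qquad
\Psi=2\sum_j\int_0^1\langle h^+_\theta,\Av_{B_j}h^-_\theta\rangle\,d\theta .
\]
We now replace $\Av_{B_j}$ by $P_j$ in both formulas. Define
\[
\tilde{s}=\max\Big\{0,\ \frac12\sum_j(1-g\cdot P_jg)\Big\},\qquad
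\tilde{h}^\pm_\theta=\ind\{g=\pm1\}\cdot\theta^{\tilde{s}},\qquad
W=2\sum_j\int_0^1\tilde{h}^+_\theta\cdot P_j\tilde{h}^-_\theta\,d\theta .
\]
Each of the two applications of $P_j$ reaches distance at most $D$, which gives (a). The functions $\tilde{h}^\pm_\theta$ take values in $[0,1]$, which gives (b).

For (c), note that $\|\tilde{s}-s\|\le M\gamma/2$. The map $a\mapsto\theta^a$ is $\ln(1/\theta)$-Lipschitz on $[0,\infty)$, so $\|\tilde{h}^\pm_\theta-h^\pm_\theta\|\le\ln(1/\theta)\cdot M\gamma/2$. It follows that
\[
\big|\langle\tilde{h}^+_\theta,P_j\tilde{h}^-_\theta\rangle-\langle h^+_\theta,\Av_{B_j}h^-_\theta\rangle\big|\le\gamma+M\gamma\ln(1/\theta).
\]
Since $\int_0^1\ln(1/\theta)\,d\theta=1$, the total error is at most $2M(\gamma+M\gamma)\le4M^2\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonadaptive}}

Let $\lambda=1344\,\eps_1/\eps_2$, so that $\lambda\le1/2$, and set
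\[
d=\max\{1,\lceil2\lambda\sqrt{k}\rceil\},\qquad M=\lceil2k/d^2\rceil,\qquad b=\frac{\eps_2}{168\sqrt{M}},\qquad\gamma=\frac{b}{32M^2}.
\]
If $\lambda>0$ then $M\le1+1/(2\lambda^2)\le1/\lambda^2$. So in all cases $4\eps_1\le b/2$. Let $D$ be as in Lemma~\ref{lem:local}.

Having drawn $\pi$, the tester takes independent samples of the following kind. It draws a uniformly random map $\boldsymbol{\kappa}\colon[m]\to[2k]$ and considers $g_\phi$ with $\phi=\boldsymbol{\kappa}\circ\pi$ and $t=2k$. It then draws a uniform point $\bx$ and queries the ball of radius $2D$ around it. These queries are non-adaptive.

For a candidate $Y$, let $\bY'=[2k]\setminus\boldsymbol{\kappa}([m]\setminus Y)$. Split $\bY'$ into $M$ blocks of size at most $d^2$ by some fixed rule. Let $\boldsymbol{\Psi}_Y$ be the statistic $\Psi$ for these blocks, and let $\mathbf{W}_Y$ be the value $W(\bx)$ given by Lemma~\ref{lem:local}. One sample determines $\mathbf{W}_Y$ for every candidate $Y$, and
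\begin{equation}\label{eq:bias}
\big|\E[\mathbf{W}_Y]-\E[\boldsymbol{\Psi}_Y]\big|\le b/8 .
\end{equation}

We always have $\phi^{-1}(\bY')\subseteq\pi^{-1}(Y)$, and each $i\in Y$ satisfies $\boldsymbol{\kappa}(i)\in\bY'$ with probability at least $1/2$. Thus (\ref{eq:fourier}) gives
\[
\Inf(\pi^{-1}(Y))/4\le\E[I(\bY')]\le\Inf(\pi^{-1}(Y)).
\]
Now apply Lemmas~\ref{lem:partition} and \ref{lem:talagrand}. If $f$ is $\eps_1$-close to a $k$-junta, then some candidate has $\E[\boldsymbol{\Psi}_Y]\le4\eps_1\le b/2$. If $f$ is $\eps_2$-far from every $k$-junta, then with probability at least $0.99$ over $\pi$, every candidate has $\E[\boldsymbol{\Psi}_Y]\ge b$.

The tester takes $O(M^2(2k+1)^Dk\log m/b^2)$ samples, and accepts if and only if the empirical mean of $\mathbf{W}_Y$ is at most $3b/4$ for some candidate $Y$. By Lemma~\ref{lem:local}(b), Hoeffding's inequality and a union bound, with probability at least $0.99$ every empirical mean differs from its expectation by less than $b/8$. Together with (\ref{eq:bias}), this shows that the tester is correct.

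The number of queries is $(2k+1)^{3D}\cdot\poly(k/\eps_2)$. If $d=1$, as is the case when $\eps_1\le\eps_2/(3000\sqrt{k})$, then $D=1$. Otherwise $d\le4\lambda\sqrt{k}$, and so $D=O(\sqrt{k}\,(\eps_1/\eps_2)\log(k/\eps_2))$. \qed

\section{A lower bound for non-adaptive testers}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}, following \cite{PRW22}. Adding dummy variables does not change the distance to $k$-juntas, so we take $n=2k$. Let $d=\lfloor\sqrt{k}\,\eps_1/(48\eps_2)\rfloor$. The theorem is trivial if $d=0$, so assume that $d\ge1$. Then $k\ge48^2$.

A function is drawn from $\Dyes$ or $\Dno$ as follows.
\begin{enumerate}
\item Draw a uniformly random set $\bK\subset[n]$ of size $k$. Call $x\in\zo^n$ \emph{high} if its Hamming weight outside $\bK$ exceeds $k/2+d$, \emph{low} if that weight is less than $k/2-d$, and \emph{central} otherwise.
\item Independently for each $a\in\zo^{\bK}$, draw a uniform sign $\br_a$, and declare $a$ \emph{active} with probability $8\eps_2$.
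\item Let $x$ be an input whose restriction to $\bK$ is $a$. If $a$ is not active or $x$ is high, the value at $x$ is $\br_a$. If $a$ is active and $x$ is central, the value is $1$. If $a$ is active and $x$ is low, the value is $\br_a$ under $\Dyes$ and $-\br_a$ under $\Dno$.
\end{enumerate}

\begin{claim}
With probability at least $0.99$, a function drawn from $\Dyes$ is $\eps_1$-close to a $k$-junta, and a function drawn from $\Dno$ is $\eps_2$-far from every $k$-junta.
\end{claim}

\begin{proof}
The fraction of central inputs is at most $(2d+1)/\sqrt{k}\le\eps_1/(16\eps_2)\le1/16$. So the high inputs and the low inputs each make up at least a $15/32$ fraction. Since $\eps_22^k\ge2^{k/2}$, Chernoff bounds show that the following both hold with probability at least $0.99$. The fraction of active strings $a$ lies in $[4\eps_2,16\eps_2]$. For each $\ell\in\bK$, at least a $0.45$ fraction of the strings $a$ have $\br_a\ne\br_{a^{(\ell)}}$.

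A function from $\Dyes$ differs from the $k$-junta $x\mapsto\br_a$ only at central inputs with $a$ active. These make up at most an $\eps_1$ fraction of all inputs.

Now consider a function from $\Dno$. Any function of the variables in $\bK$ differs from it on at least a $4\eps_2\cdot15/32>\eps_2$ fraction of inputs. Every other $k$-junta ignores some $\ell\in\bK$. Counting high inputs only, at least a $0.45\cdot15/32>1/5$ fraction of the pairs $\{x,x^{(\ell)}\}$ are bichromatic. So such a junta is at distance more than $1/10\ge\eps_2$.
\end{proof}

Fix a set of $q$ queries. Call $\bK$ \emph{bad} if some high query and some low query agree on $\bK$. Two such queries differ in more than $2d$ positions, and $\bK$ avoids a fixed set of more than $2d$ positions with probability at most $4^{-d}$. So $\bK$ is bad with probability at most $q^24^{-d}$.

Suppose that $\bK$ is not bad. Negating $\br_a$ for every active $a$ that is the restriction of a low query preserves the distribution of the signs, and it turns the answers under $\Dyes$ into the answers under $\Dno$. Hence the two distributions of answers are at total variation distance at most $q^24^{-d}$. By Yao's principle, a non-adaptive tester must have $q^24^{-d}\ge1/3-0.02$, which gives $q\ge2^{d-1}$. \qed

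\appendix

\section{Proof of Lemma~\ref{lem:partition}}\label{app:partition}

Let $J\subseteq[n]$, and consider a subcube obtained by fixing the variables in $J$. If the minority value of $f$ has density $p$ in this subcube, then the variance of $f$ there is $4p(1-p)\in[2p,4p]$. Averaging over subcubes shows that $\Inf([n]\setminus J)$ is between $2$ and $4$ times the distance from $f$ to the nearest function of the variables in $J$.

Suppose that $f$ is $\eps_1$-close to a function of the variables in $J$, where $|J|\le k$. Then any candidate $Y$ disjoint from $\pi(J)$ has $\Inf(\pi^{-1}(Y))\le\Inf([n]\setminus J)\le4\eps_1$.

Now suppose that $f$ is $\eps_2$-far from every $k$-junta, so that $\Inf([n]\setminus J)\ge2\eps_2$ whenever $|J|\le k$. Let $\bS\subseteq[n]$ be a random set with $\Pr[\bS=S]=\widehat{f}(S)^2$, so that $\Inf(H)=\Pr[\bS\cap H\ne\emptyset]$. Let $\bS^\flat$ consist of the first $\min\{|\bS|,k+1\}$ elements of $\bS$, and give each variable $\ell$ the weight $w_\ell=\Pr[\ell\in\bS^\flat]$. The total weight is at most $k+1$. Over the choice of $\pi$, the sum
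\[
Q=\sum_{\ell\ne\ell'}w_\ell w_{\ell'}\,\ind\{\pi(\ell)=\pi(\ell')\},
\]
taken over ordered pairs, has expectation at most $(k+1)^2/m\le\eps_2^2/(100k^2)$. So with probability at least $0.99$ we have $Q\le\eps_2^2/k^2$. Fix such a $\pi$.

In each nonempty part $\pi^{-1}(i)$, choose a variable of largest weight and call it the \emph{leader}. If the part has total weight $w$ and its leader has weight $w^*$, then the part contributes at least $w(w-w^*)\ge(w-w^*)^2$ to $Q$. Hence the variables of the part other than its leader have total weight at most $\eps_2/k$.

Let $Y$ be any candidate, and let $J$ be the set of leaders of the $k$ parts outside $Y$. Suppose that $\bS$ is not contained in $J$ and is disjoint from $\pi^{-1}(Y)$. Then $\bS^\flat$ is not contained in $J$ either, since it equals $\bS$ or has $k+1$ elements. So $\bS^\flat$ contains a variable, other than the leader, of one of those $k$ parts. This happens with probability at most $k\cdot\eps_2/k$. We conclude that
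\[
\Inf(\pi^{-1}(Y))\ge\Inf([n]\setminus J)-\eps_2\ge\eps_2 .\tag*{\qed}
\]

\end{document}
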